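\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\IP}{\mathbb P}
\newcommand{\IA}{\mathbb A}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\Qbar}{\overline{\IQ}}
\newcommand{\Oh}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\vx}{\mathbf x}
\newcommand{\vy}{\mathbf y}
\newcommand{\vz}{\mathbf z}

\begin{document}

\title{Counting points of fixed degree on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field of degree $m$, and let $V$ be a projective variety over $k$ of dimension $n$ and degree at least $4$. We show that $V$ has $O(X^{me\max\{n,e+1\}+\eps})$ points of degree $e$ over $k$ and height at most $X$; for quadratic points on threefolds we need $V$ to have large degree. The exponent is best possible and the constant does not depend on the equations of $V$. This extends the dimension growth theorem from rational points to algebraic points of any fixed degree. We also prove dimension growth over a number field $K$ with a constant depending on $K$ only through its degree, and with a further saving for primitive points. For $n\geq e+2$ we obtain an asymptotic formula on every variety of degree at least $5$ with finitely many linear divisors.
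\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be a number field of degree $m$ and let $V\subseteq\IP^N$ be a variety over $k$ of dimension $n$ and degree $D$. Write $Z_H(V(k;e),X)$ for the number of points of $V$ that have degree $e$ over $k$ and absolute Weil height at most $X$. By Northcott's Theorem this number is finite. We want to know how large it can be.

Most of the earlier work is about linear varieties. Schmidt \cite{Sch1} showed that
\begin{equation}\label{schmidt}
X^{me(\max\{n,e\}+1)}\ll Z_H(\IP^n(k;e),X)\ll X^{me(n+e)}
\end{equation}
for large $X$. Asymptotic formulae were found by Schanuel \cite{Scha} for $e=1$, by Schmidt \cite{Sch2} for $k=\IQ$ and $e=2$, by Gao \cite{Gao} for $k=\IQ$ and $n>e$, and by Masser and Vaaler \cite{MV} for $n=1$. Widmer \cite{W1} counted the points of $\IP^n$ that generate a given extension $K/k$. His error term is controlled by the height $\delta(K/k)$ of a smallest generator. Summing over $K$, he obtained the asymptotics on $\IP^n$ \cite{W2} and on linear varieties \cite{W3} when $n$ is larger than about $5e/2$. Guignard \cite{Gu} later enlarged this range for $\IP^n$.

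A finite projection shows that $V$ has no more points than $\IP^n$, up to a constant. For $e=1$ the dimension growth conjecture of Heath-Brown and Serre says that a non-linear variety of dimension $n\geq2$ has in fact hardly more points than $\IP^{n-1}$:
\begin{equation}\label{dg}
Z_H(V(k),X)\ll X^{mn+\eps}.
\end{equation}
For $k=\IQ$, and with a constant independent of the equations of $V$, this was proved by Browning, Heath-Brown and Salberger \cite{BHS} for $D\geq6$ and by Salberger \cite{Sa} for $D\geq4$. See \cite{CCDN} for refinements, \cite{Br} and \cite{PS} for other ground fields, and the recent preprint \cite{deg3} for $D=3$. In these results the field is fixed and the constant may depend on it. So they cannot be summed over the infinitely many extensions of degree $e$. One can apply (\ref{dg}) to the symmetric power of $V$, but this has dimension $en$, and the resulting exponent $me^2n$ is no better than the one in (\ref{schmidt}).

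Our main result, Theorem \ref{main}, is the sharp analogue of (\ref{dg}) for points of any degree. For $D\geq4$ it says that
\begin{equation}\label{intro}
Z_H(V(k;e),X)\ll X^{me\max\{n,e+1\}+\eps},
\end{equation}
again uniformly in the equations of $V$. In the single case $(n,e)=(3,2)$ we need $D\geq1000$. The exponent cannot be lowered for any $n\geq2$, $e$ and $D$. Indeed a hypersurface $X_0\Phi_0+X_1\Phi_1=0$ in $\IP^{n+1}$ contains a copy of $\IP^{n-1}$, to which the lower bound in (\ref{schmidt}) applies. For $e\geq n$ the proof of (\ref{intro}) is short and makes no use of $D$. The substance lies in the range $e<n$, where (\ref{intro}) is false for linear varieties.

We prove two further results. First, for an extension $K/k$ with $[K:\IQ]=d$ the points of $V$ that generate $K$ satisfy
\[
Z_H(V(K/k),X)\ll\delta(K/k)^{-d(n-2)/2}X^{dn+\eps},
\]
where the constant is the same for all $K$ of this degree. So the decay with the field, known from \cite{W1} for projective space, persists on non-linear varieties together with the full saving of (\ref{dg}). Second, for $D\geq5$ and $n\geq e+2$ we save a power of $X$ outside the linear subspaces of dimension $n-1$. Combined with the main theorem of \cite{W1}, this turns (\ref{intro}) into an asymptotic formula whenever there are only finitely many such subspaces.

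The proof has two parts. The first is a form of the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB} that uses only a bounded number of \emph{rational} primes. Therefore neither the discriminant nor the distribution of the prime ideals of $K$ enters. The reduction to affine surfaces is that of \cite{BHS}. The idea of comparing auxiliary surfaces for moduli which differ by one prime is Salberger's \cite{Sa}, but we do not need his global determinant estimate. The second part is a moment estimate for the number of elements in adelic boxes, taken over all fields of degree $e$ at once. Its starting point is the first successive minimum at which a lattice generates the field, a device of Schmidt \cite{Sch2}, Gao \cite{Gao} and Widmer \cite{W1}. We count the boxes by the minimal polynomial of the resulting generator. In this way we avoid Linnik's Conjecture on the number of fields of bounded discriminant. We do not treat $D=2,3$, and for $(n,e)=(3,2)$ the range $4\leq D<1000$ remains open.

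The paper is arranged as follows. Section \ref{defs} fixes the notation and Section \ref{results} states the results. In Section \ref{boxes} we collect simple facts about boxes. Section \ref{det} sets up the determinant method, and in Section \ref{surf} we apply it to the points with coordinates in one box. Section \ref{minima} deals with the minima of a box and with the exceptional quadratic case. The moment estimates are in Section \ref{sum}. In Section \ref{proofs} we put the two parts together.

\section{Definitions}\label{defs}
All fields lie in $\Qbar$. Let $K$ be a number field of degree $d$ with discriminant $\Delta_K$. For a place $w$ of $K$ let $d_w$ be the local degree, and let $|\cdot|_w$ be the absolute value extending the usual real or $p$-adic one on $\IQ$. The Weil height of a non-zero vector $\vx\in K^{N+1}$, and of the point $P\in\IP^N(K)$ it represents, is
\[
H(P)=H(\vx)=\prod_w\max_i|x_i|_w^{d_w/d}.
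\]
We write $k(P)$ for the field generated over $k$ by the ratios of the coordinates. For $U\subseteq\IP^N(\Qbar)$ we put
\[
U(K/k)=\{P\in U;\ k(P)=K\},\qquad U(k;e)=\{P\in U;\ [k(P):k]=e\},
\]
and $Z_H(U,X)$ is the number of $P\in U$ with $H(P)\leq X$. As in \cite{W1} we set
\[
\delta(K/k)=\min\{H(1,\alpha);\ K=k(\alpha)\}.
\]

Varieties are always irreducible over $\Qbar$. The degree of an affine variety is that of its projective closure. A \emph{linear divisor} of a projective variety $V$ of dimension $n$ is a linear subspace of dimension $n-1$, defined over $\Qbar$ and contained in $V$. We write $V^\circ$ for the set of points of $V$ on no linear divisor.

\begin{definition}
A \emph{box} $\B$ in $K$ is given by radii $c_w>0$, almost all equal to $1$, with $c_w\in|K^*|_w$ for finite $w$. Its elements are the $x\in K$ with $|x|_w\leq c_w$ for all $w$, and $|\B|$ is their number. Its \emph{size} is $s(\B)=\prod_wc_w^{d_w}$.
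\end{definition}
Boxes with different radii count as different. The conditions at the finite places define a fractional ideal $\A$, which is a lattice in $K\otimes\IR$. The others define the norm
\[
\|x\|=\max_{w\mid\infty}|x|_w/c_w .
\]
For real $t>0$ the box $t\B$ arises by multiplying the infinite radii by $t$, so it has size $t^ds(\B)$. For $u\in K^*$ the box $\B/u$ has radii $c_w/|u|_w$ and size $s(\B)$. A non-zero vector $\vx$ with coordinates in $\B$ satisfies
\begin{equation}\label{height}
1\leq H(\vx)^d\leq s(\B).
\end{equation}
We write $Z(U,\B)$ for the number of points of $U\subseteq\IP^N(\Qbar)$ represented by such a vector.

\begin{definition}
A box is \emph{dyadic} if it contains $1$ and its infinite radii are powers of $2$. Then $\A^{-1}$ is integral, and its norm is the \emph{denominator} of the box. A dyadic box is \emph{reduced} if $\|1\|\leq2\|x\|$ for all non-zero $x\in\A$.
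\end{definition}
For any box, $\langle\B\rangle$ is obtained by rounding the infinite radii up to powers of $2$.

Throughout, $B\geq2$ is real and $\eps>0$ is arbitrarily small; its value may change from line to line. Implied constants may depend on $\eps$, on $d$, on the number of variables and on the degrees of the varieties involved. From Section \ref{minima} on they may also depend on $k$. Unless we say otherwise they depend on nothing else. ``Bounded'' means $O(1)$ in this sense.

\section{The main results}\label{results}
In this section $k$ is a number field of degree $m$, $e$ is a natural number, $d=me$, and $V\subseteq\IP^N$ is a variety of dimension $n\geq2$ and degree $D\geq4$. We put
\[
\kappa=\frac12+\frac1{\sqrt D},
\]
so that $\kappa\leq1$, with strict inequality for $D\geq5$.

\begin{theorem}\label{main}
Suppose $V$ is defined over $k$. If $(n,e)=(3,2)$ suppose also that $D\geq1000$. Then for $X\geq1$ we have
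\[
Z_H(V(k;e),X)\ll X^{d\max\{n,e+1\}+\eps}.
\]
If $n\geq e+2$ then moreover
\[
Z_H(V^\circ(k;e),X)\ll X^{d(n-1+\kappa)+\eps}.
\]
The implied constants depend only on $k,e,N,D$ and $\eps$.
\end{theorem}

The next theorem is about a single field. There is no exceptional case.

\begin{theorem}\label{onefield}
Let $K$ be an extension of $k$ of degree $e$, and suppose $V$ is defined over $K$. Then for $X\geq1$ we have
\[
Z_H(V(K),X)\ll X^{dn+\eps},
\]
with a constant depending only on $d,N,D$ and $\eps$. Furthermore
\[
Z_H(V(K/k),X)\ll\delta(K/k)^{-d(n-2)/2}X^{dn+\eps},
\]
with a constant depending only on $k,e,N,D$ and $\eps$.
\end{theorem}

\begin{corollary}\label{asymp}
Suppose $V$ is defined over $k$ and has only finitely many linear divisors. Suppose also that $D\geq5$ and $n\geq e+2$. Then there are $\gamma\geq0$ and $\eta>0$ such that
\[
Z_H(V(k;e),X)=\gamma X^{dn}+O(X^{dn-\eta}),
\]
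where the constant may depend on $V$. One has $\gamma>0$ if and only if some linear divisor is defined over an extension of $k$ of degree dividing $e$.
\end{corollary}

\section{Preliminaries on boxes}\label{boxes}
Uniform estimates like the first one below are familiar from the work of Loher and Masser \cite{LM}.

\begin{lemma}\label{basic}
Let $\B$ be a box in $K$.
\begin{itemize}
\item[(i)] $|\B|\ll1+s(\B)$.
\item[(ii)] $|t\B|\ll t^d|\B|$ for $t\geq1$.
\item[(iii)] $|\B|\gg s(\B)|\Delta_K|^{-1/2}$. If $\B$ spans $K$ over a subfield $k$, then also $|\B|\ll s(\B)|\Delta_K|^{-1/2}$, with a constant that may depend on $k$.
\item[(iv)] A variety in $\IA^N$ of dimension $r$ has $O(|\B|^r)$ points in $\B^N$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $q$ be the least natural number with $q^d>2^ds(\B)$. By (\ref{height}) the box $(2/q)\B$ contains only $0$. So $\B$ injects into $\A/q\A$, which has $q^d$ elements. This proves (i).

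The ball $\|x\|\leq t$ in $K\otimes\IR$ is covered by $O(t^d)$ balls of radius $1/2$. Taking differences we see that each has at most $|\B|$ points of $\A$. This proves (ii).

The volume of the unit ball divided by the determinant of $\A$ has order $s(\B)|\Delta_K|^{-1/2}$. Averaging over the translates of the ball of radius $1/2$ gives the lower bound in (iii). If $\B$ spans $K$ over $k$, then multiplying by an integral basis of $k$ shows that all $d$ successive minima of $\A$ are bounded. So $\A$ has a fundamental domain of bounded diameter, and the upper bound follows by comparing volumes.

Finally (iv) follows by induction on $r$: fix the value of a non-constant coordinate and use B\'ezout's Theorem.
\end{proof}

\begin{lemma}\label{dyadic}
There are $O(B^\eps)$ dyadic boxes in $K$ of size at most $B$ with a given denominator. If $\B$ is dyadic and $1\in\mu\B$, then its denominator is at most $\mu^ds(\B)$.
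\end{lemma}
\begin{proof}
A box containing $1$ has all radii at least $1$, and the denominator is the finite part of the size. This gives the second claim. It also leaves $O(\log B)$ choices for each infinite radius. The number of integral ideals of norm $a\leq B$ is at most the number of ways to write $a$ as a product of $d$ natural numbers, which is $O(B^\eps)$.
\end{proof}

\begin{lemma}\label{reduce}
Every $P\in\IP^N(K)$ has coordinates in a reduced box of size at most $(2H(P))^d$.
\end{lemma}
\begin{proof}
Let $\vx$ represent $P$, and let $\B$ have radii $\max_i|x_i|_w$. Choose a non-zero $u\in\B$ of least norm. Then $\langle\B/u\rangle$ is reduced and contains the coordinates of $\vx/u$.
\end{proof}

\begin{lemma}\label{fibres}
Fix $t>0$. The map $(\B,u)\mapsto\langle t\B/u\rangle$, defined for reduced $\B$ and $u\in K^*$, has fibres of bounded cardinality, uniformly in $t$.
\end{lemma}
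\begin{proof}
Consider the lattice and the norm of the image box. The element $1/u$ lies in this lattice, and its norm is at most four times the least norm of a non-zero element. By a packing argument there are at most $9^d$ such elements. Once $u$ is known, the image determines $\B$.
\end{proof}

\begin{lemma}\label{first}
The number of reduced boxes in $K$ of size at most $B$ is $O(|\Delta_K|^{1/2}B^\eps)$. The sum of $|\B|$ over these boxes is $O(B^{1+\eps})$.
\end{lemma}
\begin{proof}
Let $\B$ be reduced and $\mu=\|1\|$. The box $(\mu/3)\B$ contains only $0$, so $\mu^ds(\B)\ll|\Delta_K|^{1/2}$ by Lemma \ref{basic}(iii). Lemma \ref{dyadic} now gives the first claim. For non-zero $u\in\B$ the box $\langle\B/u\rangle$ is dyadic of size at most $2^dB$. By Lemma \ref{dyadic} there are $O(B^{1+\eps})$ such boxes, so the second claim follows from Lemma \ref{fibres}.
\end{proof}

\section{The determinant method}\label{det}
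We start with a standard reduction to hypersurfaces; compare \cite{BHS}.

\begin{lemma}\label{project}
Let $V\subsetneq\IP^N$ be a variety of dimension $n\geq1$ and degree $D$. There are $n+2$ linear forms with bounded rational integer coefficients and no common zero on $V$ which map $V$ onto a hypersurface $\Phi(X_0,\dots,X_{n+1})=0$ of degree $D$, with fibres of bounded cardinality. We may require $\Phi(X_0,X_1,0,\dots,0)$ to be squarefree and, if $n\geq2$, $\Phi(X_0,X_1,X_2,0,\dots,0)$ to be absolutely irreducible.

Similarly, a variety of dimension $r<N$ in $\IA^N$ is mapped onto a hypersurface of the same degree in $\IA^{r+1}$ by a linear map with bounded integer coefficients.
\end{lemma}
\begin{proof}
A generic projection is finite and birational onto its image, and the conditions on $\Phi$ hold generically by Bertini's Theorem. The varieties of given dimension and degree are parametrized by a constructible subset of a Chow variety. The pairs consisting of a variety and a matrix for which the conclusion fails form a constructible set. So for each variety the bad matrices are zeros of a non-zero polynomial of bounded degree. Such a polynomial is non-zero at some bounded integer point.
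\end{proof}

Now let $f\in K[X_1,\dots,X_{r+1}]$ be absolutely irreducible of degree $D$, and let $q$ be a squarefree natural number. We call a zero $\vx\in K^{r+1}$ of $f$ \emph{$q$-regular} if, at every place dividing $q$, the coefficients of $f$ and the coordinates of $\vx$ are integral and some partial derivative of $f$ at $\vx$ is a unit. The prime factors of $q$ are allowed to ramify in $K$.

Suppose $\mathfrak p^a$ exactly divides $q\Oh_K$. There are at most $D(N\mathfrak p)^r$ non-singular zeros modulo $\mathfrak p$, and each has $(N\mathfrak p)^{r(a-1)}$ lifts modulo $\mathfrak p^a$. So if $q$ has a bounded number of prime factors, then
\begin{equation}\label{classes}
\text{the $q$-regular zeros lie in $O(q^{dr})$ residue classes modulo $q$.}
\end{equation}

\begin{lemma}\label{determinant}
For $\eta>0$ there are $t$ and $C$, depending only on $r,D,d$ and $\eta$, with the following property. Let $S$ be a set of $q$-regular zeros of $f$ in one residue class modulo $q$. Suppose that either
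\begin{itemize}
\item[(i)] $S\subseteq\B^{r+1}$ for a box $\B\ni1$ of size at most $B$, and $q^d\geq CB^{D^{-1/r}+\eta}$; or
\item[(ii)] $r=1$, $H(1,\vx)^d\leq B$ for all $\vx\in S$, and $q^d\geq CB^{2/D+\eta}$.
\end{itemize}
Then some polynomial of degree at most $t$, not divisible by $f$, vanishes on $S$.
\end{lemma}
\begin{proof}
Fix a graded monomial order. Take the monomials of degree at most $t$ that are not divisible by the leading monomial of $f$. No non-trivial linear combination of them is divisible by $f$. Let $J$ be their number and $\Sigma$ the sum of their degrees. Let $\Sigma'$ be the least possible sum of the degrees of $J$ distinct monomials in $r$ variables. As $t$ tends to infinity we have
\begin{equation}\label{asym}
J\sim\frac{Dt^r}{r!},\qquad\Sigma\sim\frac r{r+1}\,tJ,\qquad\Sigma'\sim\frac r{r+1}\,D^{1/r}tJ .
\end{equation}
It suffices to show that the determinant $\Omega$ of these monomials at any $J$ points of $S$ vanishes.

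Let $w$ divide $q$, and let $\vx_0\in S$. Say the last partial derivative of $f$ at $\vx_0$ is a unit at $w$. By Hensel's Lemma every point of $S$ has the form $\vx_0+(\vy,\varphi(\vy))$, where $\varphi$ is a fixed power series in $r$ variables with $w$-integral coefficients and $|y_i|_w\leq|q|_w$. So our monomials become integral power series in $\vy$. In the Cauchy--Binet expansion of $\Omega$ each non-zero term involves $J$ distinct monomials in $\vy$. Hence $|\Omega|_w\leq|q|_w^{\Sigma'}$.

In case (i) we have $|\Omega|_w\leq c_w^\Sigma$ at the other finite places and $|\Omega|_w\leq J!\,c_w^\Sigma$ at the infinite ones. All $c_w$ are at least $1$. So if $\Omega\neq0$ the product formula gives $q^{d\Sigma'}\leq J!^dB^\Sigma$. In case (ii) we bound the row of $\vx$ by $\max\{1,|x_1|_w,|x_2|_w\}^t$ and get $q^{d\Sigma'}\leq J!^dB^{tJ}$. By (\ref{asym}) either inequality contradicts the hypothesis if first $t$ and then $C$ is large enough.
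\end{proof}

\begin{lemma}\label{badprimes}
Let $S$ be a set of zeros $\vx\in K^{r+1}$ of $f$ with $H(1,\vx)^d\leq B$. After multiplying $f$ by an element of $K^*$, there is a polynomial $G$ of degree at most $D$, not divisible by $f$, with the following property. If $\vx\in S$ and $G(\vx)\neq0$, then the product of the primes $p$ for which $\vx$ is not $p$-regular is at most $B^{O(1)}$.
\end{lemma}
\begin{proof}
If some polynomial of degree at most $D$ that is not proportional to $f$ vanishes on $S$, take it as $G$. Otherwise the coefficients of $f$ are proportional to minors of the matrix of monomials evaluated on $S$. We scale $f$ so that one coefficient is $1$. Then every coefficient has height at most $B^{O(1)}$. Let $G$ be a non-zero partial derivative of $f$.

If $\vx$ is not $p$-regular, then $|y|_w>1$ for some $w\mid p$, where $y$ is a coefficient of $f$, a coordinate of $\vx$, or $1/G(\vx)$. This forces $|y|_w^{d_w}\geq p$. So for each $y$ the product of these primes is at most $H(1,y)^d\leq B^{O(1)}$.
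\end{proof}

We obtain the basic estimates of \cite{BP} and \cite{HB} with constants that are independent of the field.

\begin{proposition}\label{cover}
{\rm(i)} Let $W\subsetneq\IA^N$ be a variety of dimension $r\geq1$ and degree $D$, and let $\B\ni1$ be a box in $K$ of size at most $B$. Then $W\cap\B^N$ is covered by $O(B^{rD^{-1/r}+\eps})$ proper subvarieties of $W$ of bounded degree.

{\rm(ii)} A curve in $\IP^2$ of degree $D\geq2$, defined over $K$, has $O(B^{2/D+\eps})$ points $P$ over $K$ with $H(P)^d\leq B$.
\end{proposition}
\begin{proof}
If $W$ is not defined over $K$, its $K$-points lie in its intersection with a different conjugate, and we are done. Otherwise Lemma \ref{project} allows us to assume that $W$ is a hypersurface $f=0$; this enlarges $\B$ by a bounded factor.

Choose a large but bounded number of primes $p$ with
\[
CB^{D^{-1/r}+\eta}\leq p^d\ll B^{D^{-1/r}+\eta}.
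\]
By Lemma \ref{badprimes} each point outside $G=0$ is $p$-regular for one of them. Now (i) follows from (\ref{classes}), Lemma \ref{determinant}(i) and B\'ezout's Theorem. For (ii) we discard the points at infinity and argue in the same way with Lemma \ref{determinant}(ii).
\end{proof}

\section{Counting in one box}\label{surf}
In this section $\B\ni1$ is a box in $K$ of size at most $B$. We call a polynomial $f$ in three variables over $K$ \emph{admissible} if it has degree $D\geq4$ and its homogeneous part $f_D$ of degree $D$ is absolutely irreducible. Then $f$ is absolutely irreducible too. Let $\mathcal Z$ be the set of $K$-points of the curve $f_D=0$ in $\IP^2$. Proposition \ref{cover}(ii) gives
\begin{equation}\label{directions}
\sum_{\vz\in\mathcal Z,\ H(\vz)^d\geq T}H(\vz)^{-d}\ll T^{2/D-1+\eps}\qquad(T\geq1).
\end{equation}
We write $\partial_\vz$ for the derivative in the direction $\vz$. For $\vz\neq0$ we have $\partial_\vz f_D\neq0$, since otherwise $f_D$ would be a form in two variables and so reducible.

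\begin{lemma}\label{lines}
Let $f$ be admissible. The surface $f=0$ contains a bounded number of lines in any given direction. Suppose a line on the surface has at least two points in $\B^3$. Then its direction $\vz$ lies in $\mathcal Z$, and its points in $\B^3$ have the form $\vx_0+\tau\vz$, where $\tau$ lies in a box $\mathcal T$ of size $2^ds(\B)H(\vz)^{-d}$. Their number is $O(BH(\vz)^{-d})$.
\end{lemma}
\begin{proof}
The lines in direction $\vz$ are components of $f=\partial_\vz f=0$, and these two polynomials are coprime. The direction of a line on the surface is a zero of $f_D$. If $\vx_0$ and $\vx_0+\tau\vz$ lie in $\B^3$, then $\tau\vz\in(2\B)^3$. So we get $\mathcal T$ on dividing the radii of $2\B$ by $\max_i|z_i|_w$. This box has a non-zero element, so its size is at least $1$, and Lemma \ref{basic}(i) finishes the proof.
\end{proof}

\begin{proposition}\label{surface}
Let $f$ be admissible. With $O(B^{\kappa+\eps})$ exceptions, each zero of $f$ in $\B^3$ lies on a line of the surface whose direction $\vz\in\mathcal Z$ satisfies $H(\vz)^d\leq B^{1/2}$. The total number of zeros in $\B^3$ is $O(B^{1+\eps})$.
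\end{proposition}
\begin{proof}
We shall show that
\begin{equation}\label{claim}
\text{the zeros in $\B^3$ are covered by $O(B^{\kappa+\eps})$ points and lines on the surface.}
\end{equation}
This is enough. Lines with only one point in $\B^3$ can be counted as points. By Lemma \ref{lines} and (\ref{directions}) the other lines carry $O(B)$ points in all, and those with $H(\vz)^d>B^{1/2}$ carry $O(B^{1/2+1/D+\eps})$ points.

Normalize $f$ and choose $G$ as in Lemma \ref{badprimes}. The zeros with $G=0$ lie on a bounded number of curves of bounded degree. Those curves that are not lines have $O(B^{1/2+\eps})$ points by Proposition \ref{cover}(i). So we need only consider zeros with $G\neq0$.

Put $\rho=1/\sqrt D$. Let $u$ be a large natural number and $\eta=1/u$; constants may depend on $u$. Let $t$ be as in Lemma \ref{determinant} for $f$. Let $C$ be large enough for that lemma to apply to $f$ and to all plane curves of degree at most $Dt$. We choose disjoint sets $\mathcal P$ and $\mathcal P'$, each consisting of $L$ primes, such that
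\begin{alignat*}2
CB^{\rho+\eta}&\leq p^{du}\ll B^{\rho+\eta}&\qquad&(p\in\mathcal P),\\
B^{1/2-\rho+\eta}&\leq p^d\ll B^{1/2-\rho+\eta}&&(p\in\mathcal P').
\end{alignat*}
These primes exceed a fixed positive power of $B$. So when Lemma \ref{badprimes} is applied to $f$, or to one of these plane curves, it excludes at most $L_0$ of them for each point, where $L_0$ is bounded independently of $L$. We take $L=u+2L_0$.

A \emph{modulus} is a product $q$ of $u$ distinct primes from $\mathcal P$. Let $\xi$ be a class modulo $q$ that contains a $q$-regular zero. Then all zeros in $\xi$ are $q$-regular. By Lemma \ref{determinant} those in $\B^3$ lie on at most $Dt$ curves on the surface, each of degree at most $Dt$. We fix such a list $\mathcal L(q,\xi)$ of curves. By (\ref{classes}) the number of triples $(q,\xi,\Gamma)$ with $\Gamma\in\mathcal L(q,\xi)$ is
\begin{equation}\label{triples}
O(B^{2\rho+2\eta}).
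\end{equation}

Let $\vx\in\B^3$ be a zero with $G(\vx)\neq0$. For each modulus $q$ such that $\vx$ is $q$-regular, choose a curve $\Gamma_q\ni\vx$ from $\mathcal L(q,\vx\bmod q)$. Any two of these moduli are joined by a chain of such moduli in which one prime is exchanged at each step. We distinguish two cases.

\medskip
(1) \emph{The curves $\Gamma_q$ are not all equal.} Then $\Gamma_q\neq\Gamma_{q'}$ for two moduli whose least common multiple $q''$ has $u+1$ prime factors. The class of $\vx$ modulo $q''$ determines both lists. Distinct curves of bounded degree meet in a bounded number of points, so this class leaves a bounded number of possibilities for $\vx$. By (\ref{classes}) there are $O(B^{2(\rho+\eta)(1+\eta)})$ zeros of this kind.

\medskip
(2) \emph{All $\Gamma_q$ are equal to one curve $\Gamma$.} The curves $\Gamma$ that are lines are counted by (\ref{triples}). A curve $\Gamma$ that is not defined over $K$ has a bounded number of $K$-points. For each remaining $\Gamma$ we fix a projection $\pi$ to two of the coordinates whose image is a curve $f_\Gamma=0$ of degree at least $2$. It exists because $\Gamma$ is not a line, and its fibres on $\Gamma$ are bounded. We apply Lemma \ref{badprimes} to $f_\Gamma$ and $\pi(\Gamma\cap\B^3)$.

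Apart from a bounded number of points on each $\Gamma$, we can now find a modulus $q$ and a prime $p\in\mathcal P'$ such that $\vx$ is $q$-regular for $f$ and $\pi\vx$ is $pq$-regular for $f_\Gamma$. As $\Gamma=\Gamma_q$, the curve occurs in $\mathcal L(q,\vx\bmod q)$ for this particular $q$. Given $p$ and the triple $(q,\vx\bmod q,\Gamma)$, there are $O(p^d)$ possible classes for $\pi\vx$ modulo $pq$, by (\ref{classes}). Since $(pq)^d\geq CB^{1/2+\eta}$, Lemma \ref{determinant}(i) shows that each class accounts for a bounded number of points. So case (2) gives, outside the lines,
\[
O(B^{2\rho+2\eta}B^{1/2-\rho+\eta})=O(B^{\kappa+3\eta})
\]
zeros.

\medskip
We have $2\rho\leq\kappa$ because $D\geq4$. So (\ref{claim}) follows on taking $u$ large.
\end{proof}

For the lines in a fixed direction we use a weaker bound of Pila's type \cite{Pi}, valid in every degree.

\begin{lemma}\label{pila}
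Let $W\subsetneq\IP^N$ be a non-linear variety of dimension $n-1\geq1$. Then $Z(W,\B)\ll|\B|^{n-1}B^{1/2+\eps}$.
\end{lemma}
\begin{proof}
If $W$ is not defined over $K$, its $K$-points lie on subvarieties of dimension at most $n-2$ and bounded total degree. We apply Lemma \ref{basic}(iv) to the cones over them.

Otherwise, by Lemmas \ref{project} and \ref{basic}(ii), we may assume that $W$ is a hypersurface $\Phi(X_0,\dots,X_n)=0$ with $\Phi(X_0,X_1,0,\dots,0)$ squarefree. Fixing $X_2,\dots,X_n$ in $\B$ leaves an equation in two variables. Its non-linear components have $O(B^{1/2+\eps})$ points in $\B^2$ by Proposition \ref{cover}(i).

The direction $\vz=(z_0,z_1,0,\dots,0)$ of a linear component is one of the zeros of the squarefree binary form, and $\partial_\vz\Phi$ vanishes on the component. The point $\vz$ is non-singular on $W$ and $\deg\Phi\geq2$, so $W$ is not a cone with vertex $\vz$. Hence $\partial_\vz\Phi\neq0$. By Lemma \ref{basic}(iv) the system $\Phi=\partial_\vz\Phi=0$ has $O(|\B|^{n-1})$ solutions.
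\end{proof}

\begin{proposition}\label{onebox}
Let $V\subseteq\IP^N$ be defined over $K$, of dimension $n\geq2$ and degree $D\geq4$. Then
\[
Z(V,\B)\ll|\B|^{n-1}\min\{|\B|^2,B^{1+\eps}\},\qquad Z(V^\circ,\B)\ll|\B|^{n-1}B^{\kappa+\eps}.
\]
\end{proposition}
\begin{proof}
Take $\Phi$ as in Lemma \ref{project}. The vectors to be counted are mapped, with bounded fibres, to zeros $\vy$ of $\Phi$ in $(c\B)^{n+2}$, where $c\geq1$ is bounded. There are $O(|\B|^{n-1})$ choices for $y_3,\dots,y_{n+1}$. For every choice the polynomial
\begin{equation}\label{slice}
f=\Phi(X_0,X_1,X_2,y_3,\dots,y_{n+1})
\end{equation}
is admissible. The first estimate follows from Lemma \ref{basic}(iv) and Proposition \ref{surface}.

The form $f_D$, and hence $\mathcal Z$, is the same for all choices. So Proposition \ref{surface} also shows that all but $O(|\B|^{n-1}B^{\kappa+\eps})$ zeros satisfy $\partial_\vz\Phi(\vy)=0$ for some $\vz\in\mathcal Z$ with $H(\vz)^d\ll B^{1/2}$. By Proposition \ref{cover}(ii) there are $O(B^{1/D+\eps})$ such $\vz$. Each $\partial_\vz\Phi$ is a non-zero form of degree $D-1$, so it cuts out a divisor of bounded degree on $V$. The linear components do not meet $V^\circ$, and Lemma \ref{pila} applies to the others. As $1/2+1/D\leq\kappa$, the second estimate follows.
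\end{proof}

\section{The minima of a box}\label{minima}
Now let $[K:k]=e\geq2$ and $d=me$. A box is \emph{primitive} if it is reduced and its elements generate $K$ over $k$. In this section $\B$ is primitive of size at most $B$.

Put $v_1=1$. For $2\leq i\leq e$ let $v_i$ be an element of $\A$ of least norm outside $kv_1+\dots+kv_{i-1}$. We write
\[
\lambda_i=\|v_i\|,\qquad\nu_i=\lambda_i^{-m}.
\]
Then $\lambda_1/2\leq\lambda_2\leq\dots\leq\lambda_e$. Let $j$ be the dimension of the $k$-span of $\B$, so that $\lambda_i\leq1$ precisely for $i\leq j$.

\begin{lemma}\label{coords}
There is a bounded natural number $c$ such that every $x\in\A$ has the form $c^{-1}\sum_ia_iv_i$, with $a_i\in\Oh_k$ and $|a_i|_v\ll\|x\|/\lambda_i$ for all $v\mid\infty$. Moreover $|\B|\asymp\nu_1\cdots\nu_j$.
\end{lemma}
\begin{proof}
Let $\omega_1,\dots,\omega_m$ be an integral basis of $k$. The $d$ elements $\omega_hv_i$ of $\A$ are independent over $\IQ$ and have norms $\asymp\lambda_i$. Every element of norm less than $\lambda_i/2$ lies in $kv_1+\dots+kv_{i-1}$. Hence the successive minima of $\A$ are, up to bounded factors, the $\lambda_i$, each repeated $m$ times.

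By Minkowski's Second Theorem and Hadamard's inequality, the $\omega_hv_i$ therefore generate a sublattice of bounded index and have bounded orthogonality defect. The first claim follows by Cramer's rule. It implies $|\B|\ll\nu_1\cdots\nu_j$. For the lower bound take all $\sum_{i\leq j}a_iv_i$ with $a_i\in\Oh_k$ and $|a_i|_v\leq1/(e\lambda_i)$.
\end{proof}

As in \cite{Gao} and \cite{W1}, let $l$ be minimal with $k(v_1,\dots,v_l)=K$. Then $2\leq l\leq j$. The field $K_0=k(v_1,\dots,v_{l-1})$ is a proper subfield of $K$, so
\begin{equation}\label{l}
l-1\leq[K_0:k]\leq e/2 .
\end{equation}
By \cite[Lemma 3.3]{W1} some combination $\alpha$ of $v_1,\dots,v_l$ with coefficients in $\{0,\dots,e-1\}$ generates $K$ over $k$. It satisfies $\|\alpha\|\ll\lambda_l$. We put
\[
M=(\nu_1\nu_l)^{e/2}=(\lambda_1\lambda_l)^{-d/2}\geq1.
\]

\begin{lemma}\label{M}
We have $|\B|\ll\nu_1^{l-1}\nu_l^{j-l+1}\ll M\ll B\,\delta(K/k)^{-d/2}$.
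\end{lemma}
\begin{proof}
The first inequality follows from Lemma \ref{coords}. The second follows from $\nu_1\gg\nu_l\geq1$, $j\leq e$ and (\ref{l}). Finally (\ref{height}) gives $1\leq\lambda_1^dB$ and $\delta(K/k)^d\leq H(1,\alpha)^d\ll\lambda_l^dB$.
\end{proof}

If $K$ has large discriminant then $B$ can be much larger than $|\B|$. For quadratic points on threefolds this makes Proposition \ref{surface} too weak, and we use the following substitute.

\begin{proposition}\label{quadratic}
Let $e=2$, let $f$ be admissible of degree $D\geq1000$, and let $c_0\geq1$ be bounded. Then $f$ has $O(\nu_1^{2+\eps})$ zeros in $(c_0\B)^3$.
\end{proposition}
\begin{proof}
Let $S$ be the surface $f=0$, and denote conjugation over $k$ by a dash. By Lemma \ref{coords} each zero has the form $\vx=c^{-1}(\mathbf a+\mathbf bv_2)$, where the six coordinates of $(\mathbf a,\mathbf b)$ lie in a box of $k$ which contains $1$ and has size $O(\nu_1)$. The invertible linear map
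\[
(\mathbf a,\mathbf b)\longmapsto c^{-1}(\mathbf a+\mathbf bv_2,\ \mathbf a+\mathbf bv_2')
\]
identifies $S\times S'$ with a variety in $\IA^6$ of dimension $4$ and degree $D^2$, which contains all these $(\mathbf a,\mathbf b)$.

We apply Proposition \ref{cover}(i) over $k$ to this variety, and then repeatedly to each resulting subvariety that dominates $S$. Such a subvariety has dimension at least $2$. It has degree at least $D$, because a linear map does not increase the degree. Now
\[
4D^{-1/2}+3D^{-1/3}+2D^{-1/2}<1/2 .
\]
So the zeros are covered by $O(\nu_1^{1/2})$ points and curves $\Gamma\subseteq S$ of bounded degree. We may assume that each $\Gamma$ is defined over $K$, since otherwise it has a bounded number of $K$-points.

If $\Gamma$ is not a line, then $\Gamma\times\Gamma'$ has degree at least $4$ and contains no line. Two more applications of Proposition \ref{cover}(i) show that $\Gamma$ carries $O(\nu_1^{1+1/2+\eps})$ zeros, which is acceptable.

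If $\Gamma$ is a line with at least two zeros, take $\vz$ and $\mathcal T$ as in Lemma \ref{lines} for the box $c_0\B$. If $\mathcal T$ does not span $K$ over $k$, the points $(\mathbf a,\mathbf b)$ are collinear, so there are $O(\nu_1)$ of them. If it does, the two halves of Lemma \ref{basic}(iii) give $|\mathcal T|\ll|\B|H(\vz)^{-d}$. By Lemma \ref{lines} and (\ref{directions}) these lines together carry $O(|\B|)$ zeros, and $|\B|\ll\nu_1^2$.
\end{proof}

\section{Summation over the fields}\label{sum}
The next lemma counts fields and boxes together. Its constant depends only on $d$ and $\eps$.

\begin{lemma}\label{polys}
Let $F$ be a number field of degree $d/r$, and let $0<\mu\leq\min\{1,\lambda\}$. Consider the pairs $(\beta,\B)$ where $\beta$ has degree $r$ over $F$, and $\B$ is a dyadic box in $F(\beta)$ of size at most $B$ with $1\in\mu\B$ and $\beta\in\lambda\B$. Their number is
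\[
\ll B^{r+1+\eps}(\lambda\mu)^{d(r+1)/2}.
\]
\end{lemma}
\begin{proof}
By (\ref{height}) we may assume $B\mu^d\geq1$. Let $\mathcal N$ be the box in $F$ with radii $b_v=\prod_{w\mid v}c_w^{d_w/d_v}$. It is dyadic, and it has the same size and denominator as $\B$. By Lemma \ref{dyadic} there are $O(B^{1+\eps}\mu^d)$ possibilities for $\mathcal N$.

For $1\leq i\leq r$ let $\sigma_i\in F$ be the $i$-th elementary symmetric function of the conjugates of $\beta$ over $F$. We regard each of its terms as a product of $i$ conjugates of $\beta$ and $r-i$ conjugates of $1$. This gives $|\sigma_i|_v\leq b_v$ for finite $v$, and $|\sigma_i|_v\leq2^r\lambda^i\mu^{r-i}b_v$ for infinite $v$. So by Lemma \ref{basic}(i), once $\mathcal N$ is fixed, the number of possible $\sigma_i$ is
\[
\ll1+B(\lambda^i\mu^{r-i})^{d/r}\ll B(\lambda^i\mu^{r-i})^{d/r}.
\]
The $\sigma_i$ leave at most $r$ choices for $\beta$. Then the field and the denominator of $\B$ are known, which leaves $O(B^\eps)$ choices for $\B$. Multiplying these bounds proves the lemma.
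\end{proof}

\begin{proposition}\label{moments}
Let $e\geq2$. In the sums below let $\B$ run over the primitive boxes of size at most $B$ in all extensions $K$ of $k$ of degree $e$. Then
\begin{alignat}2
\label{m1}\sum|\B|^{e+1}&\ll B^{e+1+\eps},\\
\label{m2}\sum|\B|^e\min\{|\B|^2,B\}&\ll B^{e+1+\eps}&\qquad&\text{if }e\geq3,\\
\label{m3}\sum|\B|^2\nu_1^2&\ll B^{3+\eps}&&\text{if }e=2.
\end{alignat}
\end{proposition}
\begin{proof}
We sort the boxes according to $j$, $l$ and the integers $n_i\geq0$ with $2^{-n_i-1}<\lambda_i\leq2^{-n_i}$ for $1\leq i\leq j$. As $\lambda_i\geq\lambda_1/2\gg B^{-1/d}$, there are $O(B^\eps)$ classes. So it suffices to treat one class. In it the quantities $\nu_1,\dots,\nu_j$, $M$ and $|\B|$ are constant up to bounded factors. Let $R$ be the number of its boxes.

We apply Lemma \ref{polys} with $F=k$, $\beta=\alpha$, $\mu=2^{-n_1}$, and $\lambda$ a suitable constant multiple of $2^{-n_l}$. This gives
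\begin{equation}\label{R1}
R\ll(B/M)^{e+1}B^\eps .
\end{equation}
Now (\ref{m1}) follows from Lemma \ref{M}.

If $e=2$ then $j=l=2$ and $M=\nu_1\nu_2\asymp|\B|$. We may take for $\beta$ any $v_2+a$ with $a\in\Oh_k$ and $|a|_v\leq\lambda_2/\lambda_1$ for $v\mid\infty$. There are $\gg\nu_1/\nu_2$ of these. Hence $R\ll(\nu_2/\nu_1)(B/M)^3B^\eps$, which implies (\ref{m3}).

For (\ref{m2}) let $e\geq3$. In view of (\ref{R1}) it is enough to prove one of the estimates
\begin{equation}\label{either}
|\B|^{e+2}\ll M^{e+1},\qquad R\ll(B/|\B|)^eB^\eps .
\end{equation}
We use two known bounds for the number of extensions of $k$ of degree $g$ whose discriminant has absolute value at most $Y$. It is $O(Y^{(g+2)/4})$ by Schmidt \cite{Sch3}, and for $g=3$ it is $O(Y)$ by Datskovsky and Wright \cite{DW}. By (\ref{l}) one of the following three cases occurs.

\medskip
(1) \emph{$j=e$.} Lemma \ref{basic}(iii) gives $|\Delta_K|^{1/2}\ll B/|\B|$. For every $e\geq3$ the bounds just quoted are $O(Y^{(e-1)/2})$, so there are $O((B/|\B|)^{e-1})$ fields. By Lemma \ref{first} each has $O(B^{1+\eps}/|\B|)$ reduced boxes. This proves the second estimate in (\ref{either}).

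\medskip
(2) \emph{$j\leq e-1$ and $l-1\leq(e-1)/2$.} Lemma \ref{M} gives
\[
|\B|\ll\nu_1^{l-1}\nu_l^{e-l}\ll(\nu_1\nu_l)^{(e-1)/2}=M^{(e-1)/e}.
\]
As $(e-1)(e+2)\leq e(e+1)$, the first estimate in (\ref{either}) holds.

\medskip
(3) \emph{$l-1=e/2$.} Put $g=e/2\geq2$. Then $v_1,\dots,v_g$ is a basis of $K_0$ over $k$, and $[K:K_0]=2$. Put
\[
A=B\nu_l^{-e},\qquad\phi=\nu_1\cdots\nu_g\,\nu_l^{-g},\qquad y=\sqrt A/\phi .
\]
The elements of $2\lambda_l\B$ that lie in $K_0$ form a box $\C$ in $K_0$ with $s(\C)^2\leq s(2\lambda_l\B)\ll A$. This box contains $v_1,\dots,v_g$. As at the end of the proof of Lemma \ref{coords} we have $|\C|\gg\phi$. So Lemma \ref{basic}(iii) gives $|\Delta_{K_0}|^{1/2}\ll y$. In particular $y\gg1$, and there are $O(y^{(g+2)/2})$ possibilities for $K_0$.

Fix $K_0$, and put $t=2^{2-n_l}$. Each box $\B$ gives $\gg\phi^2$ pairs $(u,u')\in\C^2$ with $u\neq0$. To such a pair we attach
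\[
\beta=(v_l+u')/u,\qquad\B'=\langle t\B/u\rangle .
\]
Then $K=K_0(\beta)$, and $\B'$ is a dyadic box of size $O(A)$ containing $\beta$. By Lemma \ref{fibres} each $(\beta,\B')$ comes from a bounded number of triples $(\B,u,u')$. By Lemma \ref{polys}, with $F=K_0$, $r=2$ and $\lambda=\mu=1$, there are $O(A^3B^\eps)$ pairs $(\beta,\B')$. Since $g\geq2$ and $A,y\gg1$, we conclude that
\[
R\ll y^{(g+2)/2}A^3\phi^{-2}B^\eps=y^{(g+6)/2}A^2B^\eps\ll y^{2g}A^gB^\eps=(A/\phi)^eB^\eps .
\]
Finally $|\B|\ll\nu_1\cdots\nu_g\,\nu_l^g=B\phi/A$. So the second estimate in (\ref{either}) holds.
\end{proof}

\section{Proofs of the main results}\label{proofs}
Put $B=(2X)^d$. By Lemma \ref{reduce} every point of $\IP^N(K)$ of height at most $X$ has coordinates in a reduced box of size at most $B$. If the point generates $K$ over $k$, then the box is primitive.

\begin{proof}[Proof of Theorem \ref{onefield}]
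Proposition \ref{onebox} and Lemma \ref{first} give, for any set of reduced boxes in $K$ of size at most $B$,
\[
\sum Z(V,\B)\ll B^{1+\eps}\sum|\B|^{n-1}\ll B^{2+\eps}\max|\B|^{n-2}.
\]
The constants do not involve $k$. The first claim follows from Lemma \ref{basic}(i). For $e\geq2$ the second follows from Lemma \ref{M}, and for $e=1$ it coincides with the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We sum over the primitive boxes of size at most $B$ in all extensions of degree $e$; if $e=1$ we sum over the reduced boxes of size at most $B$ in $k$. Since $|\B|\ll B$, the estimate (\ref{m1}), or Lemma \ref{first} if $e=1$, gives
\begin{equation}\label{allmoments}
\sum|\B|^h\ll B^{\max\{h,e+1\}+\eps}\qquad(0\leq h\leq n+1).
\end{equation}
We have to estimate $\sum Z(V,\B)$, and we use Proposition \ref{onebox}.

If $n\leq e$ we use $Z(V,\B)\ll|\B|^{n+1}$ and get $O(B^{e+1+\eps})$. If $n\geq e+2$ we use (\ref{allmoments}) with $h=n-1$. This gives $O(B^{n+\eps})$ for $V$, and $O(B^{n-1+\kappa+\eps})$ for $V^\circ$.

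There remains the case $n=e+1$. For $e=1$ it is contained in Theorem \ref{onefield}. For $e\geq3$ it follows from (\ref{m2}). For $e=2$ we apply Proposition \ref{quadratic} to the polynomials (\ref{slice}). Since $\nu_1\leq B$, this yields $Z(V,\B)\ll|\B|^2\nu_1^2B^\eps$, and (\ref{m3}) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{asymp}]
Here the constants may depend on $V$. Let $E$ be the union of the intersections of two distinct linear divisors. By Lemma \ref{basic}(iv) and (\ref{allmoments}), the set $E$ has $O(X^{d(n-1)+\eps})$ points of degree at most $e$ and height at most $X$.

Let $\Pi$ be a linear divisor and $k_\Pi$ its field of definition over $k$. If $P\in\Pi$ is not in $E$, then every automorphism fixing $k(P)$ preserves $\Pi$, so $k_\Pi\subseteq k(P)$. Hence Theorem \ref{main} gives
\begin{equation}\label{split}
Z_H(V(k;e),X)=\sum_\Pi\sum_KZ_H(\Pi(K/k_\Pi),X)+O(X^{d(n-1+\kappa)+\eps}),
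\end{equation}
where $K$ runs over the extensions of $k$ of degree $e$ that contain $k_\Pi$.

We identify $\Pi$ with $\IP^{n-1}$ over $k_\Pi$. The restrictions of the maximum norms form an adelic Lipschitz system on each $K$, whose associated constants are bounded independently of $K$; see \cite[Remark 2.3]{W1}. So \cite[Theorem 3.1]{W1} gives
\[
Z_H(\Pi(K/k_\Pi),X)=\gamma_{\Pi,K}X^{dn}+O(h_KR_KX^{dn-1})
\]
with $\gamma_{\Pi,K}>0$, where $h_K$ is the class number and $R_K$ the regulator.

Let $T\geq1$. The number of fields with $\delta(K/k)\leq T$ and their discriminants are bounded by a polynomial in $T$, and $h_KR_K\ll|\Delta_K|$. So the error terms for these fields add up to $O(T^cX^{dn-1})$ for some constant $c>0$. Fields with $\delta(K/k)>T$ occur only if $e\geq2$. We have $Z(\Pi,\B)\ll|\B|^n$ and $n\geq e+2$. So by Lemma \ref{M} and (\ref{m1}) these fields contribute $O(T^{-1/2}X^{dn+\eps})$ points outside $E$.

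Write $\gamma(T)$ for the sum of all $\gamma_{\Pi,K}$ with $\delta(K/k)\leq T$. We have shown that
\[
X^{-dn}Z_H(V(k;e),X)=\gamma(T)+O\bigl(T^cX^{-1}+T^{-1/2}X^\eps+X^{-d(1-\kappa)+\eps}\bigr)
\]
uniformly for $X,T\geq1$. We take $X=T^{c+1}$ and compare this formula for $T$ and for $2T$. As $\kappa<1$, we find that $\gamma(2T)-\gamma(T)\ll T^{-\eta'}$ for some $\eta'>0$. So the increasing function $\gamma(T)$ has a finite limit $\gamma$, and $\gamma-\gamma(T)\ll T^{-\eta'}$. The choice $T=X^{1/(c+1)}$ now gives the asymptotic formula. Finally $\gamma>0$ precisely when the double sum in (\ref{split}) is non-empty, that is, when $[k_\Pi:k]$ divides $e$ for some $\Pi$.
\end{proof}

\end{document}
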